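# Realization spaces of simplicial 4-polytopes are universal

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every set $V$ defined by finitely many strict polynomial inequalities over $\mathbb Z$, we construct a shellable simplicial 3-sphere whose space of convex realizations is homeomorphic to $V\times\mathbb R^N$. The same holds in every higher dimension. It follows that simplicial 4-polytopes have realization spaces of every finite homotopy type and can require doubly exponential integer coordinates. It also follows that recognizing polytopal simplicial 3-spheres, and recognizing graphs of 4-polytopes, are both complete for the existential theory of the reals.

## 1. Introduction

Let $S$ be a simplicial $(d-1)$-sphere. Its *realization space* $\mathcal R(S)$ consists of the placements of its vertices in $\mathbb R^d$ whose convex hull has boundary complex $S$, modulo affine maps. It may be empty.

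### Previous results

By Steinitz's theorem, realization spaces of 3-polytopes are open balls. Mnëv [10] showed that in unbounded dimension they can be as complicated as arbitrary semialgebraic sets. Richter-Gebert [11], announced in [12], showed that this already happens in dimension 4. His construction uses coplanarities forced by facets that are not simplices, so it says nothing about simplicial or simple polytopes, which are the generic ones.

For simplicial polytopes, universality was stated by Mnëv and proved by Adiprasito and Padrol [1], in a dimension that grows with the set being encoded. In fixed dimension only particular examples were known. The 10-vertex 4-polytope of Bokowski, Ewald and Kleinschmidt has a disconnected realization space [2, 3, 10]. Holleben and Yang [8] recently found further noncontractible examples in dimensions $d\ge5$.

Ziegler [20] posed a universality theorem for simplicial 4-polytopes as a challenge problem. Even NP-hardness of recognizing simplicial polytopes in some fixed dimension was open; see the "Simplicial Steinitz Problem" in [9] and entry CG68 in [13]. The corresponding question for graphs of polytopes is raised in [7, 9].

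### New results

**Theorem 1.** Fix $d\ge4$. Let $f_1,\dots,f_r\in\mathbb Z[\xi_1,\dots,\xi_n]$ be given by circuits of total size $\Lambda\ge n$, built from $+,-,\times$ and the constant $1$. Put
$$V=\{\xi\in\mathbb R^n: f_1(\xi)>0,\dots,f_r(\xi)>0\}.$$
One can construct in polynomial time a shellable simplicial $(d-1)$-sphere $S$ with $O(\Lambda)$ vertices such that $\mathcal R(S)$ is homeomorphic to $V\times\mathbb R^N$ for some $N$.

**Corollary 2.** Fix $d\ge 4$.

1. Every nonempty finite simplicial complex is homotopy equivalent to the realization space of a simplicial $d$-polytope.
2. Deciding whether a simplicial $(d-1)$-sphere is polytopal is $\exists\mathbb R$-complete, hence NP-hard, even if a shelling is supplied.
3. Deciding whether a graph is the graph of a $d$-polytope is $\exists\mathbb R$-complete, even for $d$-regular graphs.
4. For every $n$ there is a simplicial 4-polytope with $O(n)$ vertices such that each realization with integer vertices has a coordinate of absolute value at least $2^{2^n}$.

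Our polytopes are not neighborly. The stronger conjecture of [1], that neighborly 4-polytopes are universal, remains open.

### Method

Suppose the link of an edge of a simplicial 4-polytope contains all the other vertices. Projection along that edge gives a convex polygon. The polytope then records the flips of a regular triangulation of the polygon as its heights move linearly in time (Section 3).

The main step is a flip sequence that can be performed exactly when the polygon satisfies one tangency condition, and whose heights contribute no topology (Section 4). Tangency conditions on convex polygons turn out to be universal (Section 5).

Reading flips as tetrahedra goes back to Sleator, Tarjan and Thurston [18]. Our pulling operation is a variant of Shemer's sewing [15]. Arguments by projections with convex fibres are standard in this subject [1, 10, 11]. The proof of Theorem 1 uses no earlier universality theorem.

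## 2. Preliminaries

### Trivial maps

Call a map $X\to B$ *trivial* if some homeomorphism $X\cong B\times\mathbb R^N$ turns it into the projection. Compositions and pullbacks of trivial maps are trivial.

**Lemma 3.** Let $B$ be metrizable, and let $X\subset B\times\mathbb R^N$ be open with all fibres nonempty and convex. Then $X\to B$ is trivial.

*Proof.* A partition of unity gives a continuous section, which we translate to $0$. Let $\rho$ be the minimum of $1$ and the distance to the complement of $X$. Consider
$$(b,x)\mapsto\Bigl(b,\;x\int_0^1\frac{dt}{\rho(b,tx)}\Bigr).$$
This map is continuous and does not decrease $|x|$. In each fibre it maps the part of a ray lying in $X$ strictly increasingly onto the whole ray. Hence it is a homeomorphism onto $B\times\mathbb R^N$. ∎

### Polygons

A *polygon* on a cyclically ordered set $Q$ is a family of vectors $u_q\in\mathbb R^3$, taken up to positive scaling, with $\det(u_p,u_q,u_r)>0$ for all cyclically ordered triples. Consecutive pairs are *sides*, and other pairs are *diagonals*.

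To *insert* a vertex $v$ in a side $qq'$ is to place it between $q$ and $q'$ in the cyclic order. Geometrically, $v$ lies beyond that side. Fixing a third vertex $r$, we can write $u_v=Au_q+Bu_{q'}-u_r$. In the coordinates $(A,B)$, strict linear inequalities on $u_v$ define open convex sets.

Let $e,a$ be consecutive vertices. In the *$ea$-chart* we have $u_e=(1,0,0)$ and $u_a=(0,1,0)$, and every other vertex is a point $(x,y,1)$. These points form a strictly convex chain, running from left to right with increasing negative slopes. The slope of a chord increases when either endpoint advances along the chain.

Suppose the cyclic order is $e,a,\dots,j,\dots,p^-,p,p^+,\dots,k,\dots$, where $p^\pm$ are the neighbours of $p$. The *tangency condition* $\operatorname{Tan}(jk,ea,p)$ says that, in the $ea$-chart,
$$\operatorname{slope}(p^-p)<\operatorname{slope}(jk)<\operatorname{slope}(pp^+). \tag{1}$$
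Equivalently, the line joining $p$ to the intersection of the lines $jk$ and $ea$ meets the polygon only at $p$. In this form the condition makes sense with any line $L$ in place of $jk$.

### Heights

Let $h:Q\to\mathbb R$. A *cell* of $h$ is a set $\{q:\ell(u_q)=h(q)\}$, where $\ell$ is linear and $\ell(u_q)\le h(q)$ for all $q$. We say that $\ell$ *exposes* the cell. The cells form the regular subdivision $T(h)$. Whenever $u_q$ is rescaled, $h(q)$ is rescaled with it.

For crossing diagonals $pr$ and $qs$ there is a relation $\alpha u_p+\gamma u_r=\beta u_q+\delta u_s$ with positive coefficients. We say that $pr$ is *below* $qs$ if
$$\alpha h(p)+\gamma h(r)<\beta h(q)+\delta h(s).$$
In a triangulation, the diagonal *opposite* to a diagonal $D$ is the one obtained by flipping $D$. We use two standard facts [5].

- An edge of a triangular cell is below every diagonal crossing it.
- A triangulation equals $T(h)$ if and only if each of its diagonals is below the opposite one.

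## 3. Scripts and movies

A *script* $\Sigma$ on $Q$ is a sequence of triangulations, each obtained from the previous one by a flip, in which no removed diagonal reappears. We identify a flip with its four vertices. It *destroys* two triangles and *creates* two others.

Let $S(\Sigma)$ be the complex on $Q\cup\{o_0,o_1\}$ with the following facets:

- $\{o_0\}\cup\Delta$, for each triangle $\Delta$ of the first triangulation;
- the flips;
- $\{o_1\}\cup\Delta$, for each triangle $\Delta$ of the last triangulation;
- $\{o_0,o_1\}\cup E$, for each side $E$.

This is a shellable 3-sphere. Shell the first group, then add the flips in order. Each flip is attached along exactly two triangles, because its new diagonal has not occurred before. The result is a ball. The remaining facets form the cone from $o_1$ over its boundary, and we add them in a shelling order of that 2-sphere.

A *movie* on a polygon is a family of heights $h_t=(1-t)h_0+th_1$, $t\in\mathbb R$. It defines a pointed cone in $\mathbb R^3\times\mathbb R\times\mathbb R$, generated by
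$$(u_q,h_0(q),h_1(q))\quad(q\in Q),\qquad o_0=(0,0,1),\qquad o_1=(0,1,0).$$
Sort the supporting functionals by their values on $o_0$ and $o_1$. This shows that the proper faces of the cone are:

- $\{o_0,o_1\}$ together with a proper face of the polygon;
- $\{o_i\}$ together with a cell of $h_i$, for $i=0,1$;
- the cells of $h_t$, for $0<t<1$.

In particular, the generators span distinct extreme rays.

The movie *realizes* $\Sigma$ if the boundary complex of this cone is $S(\Sigma)$. It realizes $\Sigma$ *on $[0,\tau]$* if $t\mapsto h_{\tau t}$ realizes $\Sigma$.

Realization amounts to prescribing the sign of $\det(F,x)$ for every facet $F$ and every vertex $x\notin F$. These signs depend only on $\Sigma$, since the polygon fixes the orientation. Thus realization is an open condition. It is also a convex condition on the two heights of a single vertex when everything else is fixed.

**Lemma 4.**

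(a) A movie realizes $\Sigma$ if and only if $T(h_0)$ and $T(h_1)$ are the first and last triangulations and every flip is a cell at some time in $(0,1)$.

(b) In a realization, each flip occurs at a unique time. Each triangle is created before it is destroyed, and is a cell in between. Of two overlapping triangles, the one earlier in the script is destroyed no later than the other is created.

(c) Suppose that $D$ and $D'$ are crossing diagonals occurring in $\Sigma$, with $D'$ earlier. In a realization, $D$ is below $D'$ at all times after the creation of $D$.

*Proof.* (a) Necessity is clear. Conversely, suppose every facet of $S(\Sigma)$ is the vertex set of a face of the cone. Then so is every ridge, being an intersection of two facets. Hence the facets of $S(\Sigma)$ are simplicial facets of the cone, and they include all their neighbours. The facet-ridge graph of the cone is connected, so it has no other facets.

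(b) The supporting hyperplane of a flip determines its time. Give the facets $\{o_i\}\cup\Delta$ the time $i$. A triangle lies in two facets. Their times are distinct, and the triangle is a cell between them.

Now fix a generic point of the polygon and list the triangles containing it in script order. Their time intervals have disjoint interiors, consecutive intervals share an endpoint, and the first begins at $0$. So the intervals occur in the listed order.

(c) By (b), $D'$ is below $D$ at some time before $D$ is created, and $D$ is below $D'$ immediately after its creation. The defining inequality is affine in $t$. ∎

### Deleting vertices

A script $\Sigma'$ on $Q'\supset Q$ *extends* $\Sigma$ if it begins with the triangulations of $\Sigma$, each completed by the same set of extra triangles.

Call a script *rich* if any two vertices at distance two in the cyclic order are joined in one of its triangulations. The *fan* at a vertex is the triangulation in which every triangle contains that vertex.

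**Lemma 5.** Let $h$ realize an extension of $\Sigma$. Let $T$ be the last triangulation of $\Sigma$, let $t^*$ be the time of the latest flip of $\Sigma$, and let $t^*<\tau\le1$. Suppose that each diagonal $D$ of $T$ satisfies one of the following:

1. $D$ lies in a triangle of $T$ that is a cell of $h_\tau$;
2. the diagonal opposite to $D$ occurs in $\Sigma$.

Then $h|_Q$ realizes $\Sigma$ on $[0,\tau]$. In particular, this holds for all $\tau\in(t^*,1]$ if $\Sigma$ is rich and ends in a fan.

*Proof.* The first triangles and the flips of $\Sigma$ remain cells after restriction. At time $\tau$ every diagonal of $T$ is below the opposite one, directly in case 1 and by Lemma 4(c) in case 2. Apply Lemma 4(a). In a fan, the opposite diagonals join vertices at distance two. ∎

### Pulling a vertex

All our scripts will extend the one-flip script on a quadrilateral $q_1q_2q_3q_4$. Normalize $u_{q_1},u_{q_2},u_{q_3}$ to be the standard basis, with heights zero, and give the other $u_q$ unit length.

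Let $\mathcal M(\Sigma)$ be the space of normalized pairs $(u,h)$ realizing $\Sigma$. Let $\mathcal U(\Sigma)$ be its image in the space of normalized polygons. Call $\Sigma$ *tame* if $\mathcal M(\Sigma)\to\mathcal U(\Sigma)$ is trivial. The one-flip script only prescribes the signs of $h_0(q_4)$ and $h_1(q_4)$. It is therefore tame and imposes no condition on the polygon.

To *pull* a new vertex $v$, insert it in a side $qq'$ and add the triangle $qvq'$ to all triangulations of $\Sigma$. Then perform the flip $\{v\}\cup\Delta$ for every triangle $\Delta$ of the last triangulation, working away from $qq'$. The resulting script $\Sigma*v$ ends in the fan at $v$. It is rich if $\Sigma$ is rich.

**Lemma 6.** Let $\Sigma$ be tame, and assume:

$(*)$ every realization of $\Sigma*v$ restricts to a realization of $\Sigma$ on $[0,\tau]$ for some $\tau\in(0,1)$.

Then $\Sigma*v$ is tame, and $\mathcal U(\Sigma*v)$ consists of all polygons whose restriction lies in $\mathcal U(\Sigma)$.

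By Lemma 5, $(*)$ holds whenever $\Sigma$ is rich and ends in a fan.

*Proof.* Let $\mathcal M'$ be the open set of pairs realizing $\Sigma$ on $[0,\tau]$ for some $\tau\in(0,1)$. Take such a pair and any position of $v$ that gives a polygon. Choose $t_0$ strictly between the latest flip and $\tau$, and put
$$h_t(v)=C(t_0-t) \tag{2}$$
with $C$ large.

At time $0$ and at the old flips, $v$ is very high. It crosses the plane of each final triangle of $\Sigma$ at a time close to $t_0$, when that triangle is a cell of the old movie. At any fixed time after $t_0$ it is very low, so the subdivision is its fan. By Lemma 4(a), this movie realizes $\Sigma*v$.

Together with $(*)$ and Lemma 3, this shows that forgetting the heights of $v$ is a trivial map onto the pullback of $\mathcal M'$ to polygons on $Q\cup\{v\}$.

It remains to show that $\mathcal M'\cong\mathcal M(\Sigma)$ over the space of polygons. Let $Z$ be the set of pairs that realize $\Sigma$ on some interval and whose latest flip occurs at time $1$. The time of the latest flip is continuous, so rescaling time gives
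$$\mathcal M'\cong Z\times(0,1),\qquad \mathcal M(\Sigma)\cong\{(\zeta,\tau):\zeta\in Z\text{ realizes }\Sigma\text{ on }[0,\tau]\}.$$
In the second space, $\tau$ ranges over a nonempty open interval with left endpoint $1$. By Lemma 3, both spaces are homeomorphic to $Z\times\mathbb R$ over $Z$. ∎

## 4. Imposing a tangency condition

Let $\Sigma_1$ be a rich, tame script on $Q$ that ends in the fan at $\sigma$. We add four vertices $j,k,z,s$, so that the cyclic order becomes
$$e,\ a,\ \dots,\ j,\ \dots,\ p^-,\ p,\ p^+,\ \dots,\ \sigma,\ k,\ \dots,\ s^-,\ z,\ s .$$
All the other displayed vertices belong to $Q$. We assume:

**(H)** The diagonals $pe$, $p^+a$, $pa$ and $p^-e$ occur in $\Sigma_1$, with $pe$ before $p^+a$ and $pa$ before $p^-e$.

**Proposition 7.** There is an explicit rich, tame extension $\Sigma_4$ of $\Sigma_1$, ending in a fan, such that
$$\mathcal U(\Sigma_4)=\{u:\ u|_Q\in\mathcal U(\Sigma_1)\text{ and }\operatorname{Tan}(jk,ea,p)\}.$$

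### Construction

Put $\Sigma_2=\Sigma_1*s$. To obtain $\Sigma_3$, insert $j$ and $k$, adding one triangle for each to every triangulation of $\Sigma_2$. Then perform the following flips, where $E$ denotes a side of $Q\cup\{s\}$.

- **(J)** The flips $\{s,j\}\cup E$, for all $E$ on the arc from $e$ through $a$ to $p$, working away from the side in which $j$ was inserted.
- **(K)** The flips $\{s,k\}\cup E$, for all $E$ on the arc from $p$ to $s^-$, working away from the side in which $k$ was inserted.
- $F_1=\{s,j,p,k\}$, replacing $sp$ by $jk$.
- $F_2=\{s,e,j,k\}$, replacing $sj$ by $ke$.
- $F_3=\{e,a,j,k\}$, replacing $je$ by $ka$.

The last triangulation of $\Sigma_3$ consists of the triangles $jpk$ and $jka$, the fan at $j$ on the arc from $a$ to $p$, and the fan at $k$ on the arc from $p$ to $a$.

No diagonal is created twice. During the script, $j$ is joined to every vertex on the arc from $s$ to $p$, and $k$ to every vertex on the arc from $p$ to $a$. Hence $\Sigma_3$ is a rich script. Finally, put $\Sigma_4=\Sigma_3*z$.

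### Proof of Proposition 7

For computations we use the $ea$-chart with $s$ at the origin. We subtract a linear function, depending affinely on $t$, so that $s,e,a$ have height zero at all times. This operation is linear in the heights and does not change the cells.

Let $\mathcal U$ be the set of polygons on $Q\cup\{s,j,k\}$ that satisfy (1) and restrict to an element of $\mathcal U(\Sigma_1)$. Steps 1–5 show that $\mathcal M(\Sigma_3)$ maps trivially onto $\mathcal U$. Step 6 adds $z$.

**Step 1: the tangency condition is necessary.** Let $h$ realize $\Sigma_3$, and let $t_i$ be the time of $F_i$. By Lemma 4(b), $t_1<t_2<t_3$. By Lemma 5, the restriction of $h$ to $Q\cup\{s\}$ realizes $\Sigma_2$.

*All flips of $\Sigma_2$ occur before $t_1$.* Indeed, the latest one creates two triangles of the fan at $s$. It is therefore one of the flips that pull $s$, so it contains $\sigma$, and one of these two triangles has the edge $s\sigma$. That triangle overlaps $spk$, which comes later in the script and is destroyed at $t_1$.

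If $q$ precedes $q'$ on the chain, then $q'a$ is below $qe$ exactly when $h_t(q')<h_t(q)$. Thus (H) and Lemma 4(c) give
$$h_t(p^-)<h_t(p),\qquad h_t(p^+)<h_t(p)\qquad(t\ge t_1).$$
Likewise, $h_t(k)-h_t(j)$ is positive before $t_3$ and negative after $t_3$.

Let $\ell$ expose $F_1$ at time $t_1$, and view it as an affine function on the chart. It decreases in the upward vertical direction, because $\ell(u_a)<0$. Moreover,
$$\ell(j)<\ell(k),\qquad \ell(p^+)<h_{t_1}(p^+)<\ell(p).$$
So the slope of its level lines is greater than $\operatorname{slope}(jk)$ and less than $\operatorname{slope}(pp^+)$.

The function exposing $jpk$ at time $1$ also decreases in the upward vertical direction. It decreases from $j$ to $k$ and increases from $p^-$ to $p$. Hence $\operatorname{slope}(p^-p)<\operatorname{slope}(jk)$. This proves (1).

**Step 2: an intermediate space.** Let $Y$ be the set of tuples $(u,g,t_1,t_3)$ such that:

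- $u\in\mathcal U$ and $0<t_1<t_3<1$;
- $g$ is a movie on $Q\cup\{s\}$ realizing $\Sigma_2$;
- $T(g_{t_1})$ is the fan at $s$, or equivalently, all flips of $g$ precede $t_1$;
- $\ell^+(k)>\ell^+(j)$, where $\ell^+$ interpolates $g_{t_1}$ on $s,p,p^+$.

A realization of $\Sigma_3$ gives a point of $Y$. Only the last condition remains to be checked. With $\ell$ as in Step 1, the function $\ell^+-\ell$ vanishes on the line $sp$ and is positive at $p^+$. It is therefore positive at $k$ and negative at $j$. So $\ell^+(k)-\ell^+(j)>\ell(k)-\ell(j)>0$.

A point of $Y$ and the two heights of $j$ determine the heights of $k$, because $F_1$ must be coplanar at time $t_1$ and $F_3$ at time $t_3$. This identifies $\mathcal M(\Sigma_3)$ with an open subset of $Y\times\mathbb R^2$.

**Step 3: the fibres over $Y$ are convex.** Join two realizations in one fibre by a segment $h^\lambda$, $0\le\lambda\le1$. Along it, $F_1$ stays coplanar at time $t_1$ and $F_3$ at time $t_3$. We claim that, for adjacent facets $F,G$ of $S(\Sigma_3)$, the determinant of the five vectors $F\cup G$ never vanishes.

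If $F\cup G$ contains $o_0$ or $o_1$, or contains at most one of $j$ and $k$, the determinant is affine in $\lambda$. It has the same sign at both ends, so it does not vanish.

In every other case, $F\cup G$ contains $F_1$ or $F_3$. Indeed, a (J) flip and a (K) flip share at most two vertices, so one of $F,G$ is some $F_i$. The neighbours of $F_2$ are $F_1$, $F_3$, $\{s,e,a,j\}$ and $\{o_1,k,s,e\}$, and $F_2\cup\{a\}\supset F_3$.

So let $F\cup G=F_i\cup\{x\}$ with $i\in\{1,3\}$. Measure heights relative to the moving plane through $F_i\setminus\{k\}$. Up to a nonzero constant, the determinant is
$$(\text{velocity of }k)\cdot(\text{height of }x\text{ at time }t_i).$$
Both factors are affine in $\lambda$. At both ends, the first has the sign dictated by the direction of the flip, and the second is positive. This proves the claim.

The set of $\lambda$ for which $h^\lambda$ realizes $\Sigma_3$ is open. To see that it is closed, consider a limit point. There each facet $F$ of $S(\Sigma_3)$ spans a supporting hyperplane. Suppose another generator lies in that hyperplane. Write it as a linear combination of $F$, and evaluate the supporting functionals of the four neighbouring facets. By the claim, each is positive on exactly one vertex of $F$, so all coefficients are nonnegative. This is impossible, since the generators span distinct extreme rays. Lemma 4(a) now applies at the limit point. Hence the whole segment consists of realizations.

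**Step 4: the fibres over $Y$ are nonempty.** Fix $(u,g,t_1,t_3)\in Y$. For a side $E$ of $Q\cup\{s\}$ not containing $s$, let $\ell_E$ interpolate $g_{t_1}$ on $\{s\}\cup E$. These are linear functions on the chart, and $\ell_{ea}=0$. Write $\ell^-=\ell_{p^-p}$ and $\ell^+=\ell_{pp^+}$.

Let $\chi$ be the linear function on the chart with $\chi(j)=\chi(k)=1$. If $E,E'$ are consecutive sides meeting at $q$, then $\ell_{E'}-\ell_E$ is a positive multiple of $\det(q,\cdot)$. Its value on $k-j$ therefore has the sign of $\chi(q)$.

The function $\chi$ is negative on the direction $a$, because $s$ lies above the line $jk$. The rays from $s$ to $a,\dots,s^-$ turn through an angle less than $\pi$. So $\chi$ changes sign exactly once along this sequence, and does so before $j$.

Consequently, the numbers $\ell_E(k-j)$ start at $0$, first decrease, and then increase. In particular,
$$\begin{aligned}
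\ell_E(k-j)&\le\max\{0,\ell^-(k-j)\}&&\text{for $E$ in (J)},\\
\ell_E(k-j)&\ge\ell^+(k-j)>\ell^-(k-j)&&\text{for $E$ in (K)}.
\end{aligned}\tag{3}$$

By the definition of $Y$, we can choose $\delta$ with
$$\max\{0,\ell^-(k-j)\}<\delta<\ell^+(k-j).$$
Let $\ell$ be the strict convex combination of $\ell^-$ and $\ell^+$ with $\ell(k-j)=\delta$. It exposes the cell $sp$ of $g_{t_1}$. Extend $g$ by
$$h_t(j)=\ell(j)-C(t-t_1),\qquad h_t(k)=h_t(j)+\delta\,\frac{t_3-t}{t_3-t_1}.$$
We check Lemma 4(a) as $C\to\infty$.

- *The first triangulation and the flips of $\Sigma_2$.* These occur at fixed times before $t_1$, when $j$ and $k$ are very high.

- *The (J) flips.* The vertex $j$ crosses the plane of $\{s\}\cup E$ at a time $t_1+o(1)$, when this triangle is a cell of $g$. At that moment $k$ is above the plane by $\delta-\ell_E(k-j)+o(1)$, which is positive by (3).

- *The (K) flips.* Similarly, when $k$ crosses the plane of $\{s\}\cup E$, the vertex $j$ is above it by $\ell_E(k-j)-\delta+o(1)>0$.

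- *The flip $F_1$.* It is exposed by $\ell$ at time $t_1$.

- *The flip $F_2$.* Let $m_t$ be the multiple of the coordinate $y$ with $m_t(k-j)=h_t(k)-h_t(j)$. Near $t_1$ it is a negative multiple, so it vanishes on $s,e$ and is negative on all other vertices. Also $g_t\ge0$ near $t_1$, because $sea$ is a cell. At some time $t_1+o(1)$ we have $h_t(j)=m_t(j)$, and then $m_t$ exposes $F_2$.

- *The flip $F_3$.* At time $t_3$ the vertices $j$ and $k$ have the same very negative height. The corresponding constant function on the chart exposes $F_3$.

- *The last triangulation.* The subdivision $T(h_1)$ refines the one with heights $-1$ at $j,k$ and $0$ elsewhere. In the latter, $\{e,a,j,k\}$ is a cell, and by (1) so is $jpk$. Each side other than $ea$ that contains neither $j$ nor $k$ forms a cell with whichever of $j,k$ is closer to its line. By (1), this is $j$ for the sides between $a$ and $p$, and $k$ for those between $p$ and $e$. Finally, $h_1(k)<h_1(j)$, so the quadrilateral is divided by $ka$.

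Thus the fibre is nonempty. By Lemma 3, $\mathcal M(\Sigma_3)\to Y$ is trivial.

**Step 5: $Y\to\mathcal U$ is trivial.** First forget $t_3\in(t_1,1)$. Next forget the heights of $s$, using the original normalization at $q_1,q_2,q_3$. By Lemma 5, the result lies in
$$Y'=\{(u,g,t_1): u\in\mathcal U,\ g\text{ realizes }\Sigma_1,\ t^*(g)<t_1<1\},$$
where $t^*(g)$ is the time of the latest flip. The conditions on the heights of $s$ are strict affine inequalities, so the fibres are convex.

To find a point in a fibre, define the heights of $s$ by (2), with $t^*(g)<t_0<t_1$. For large $C$ this realizes $\Sigma_2$, with the fan at $s$ present at time $t_1$. In the chart normalization, $\ell^+/C$ tends to a linear function taking the same positive value at $p$ and $p^+$. By (1), that function is larger at $k$ than at $j$. So the fibres are nonempty.

Finally, forget $t_1$, which ranges over an interval, and use the tameness of $\Sigma_1$. We conclude that $\Sigma_3$ is tame and $\mathcal U(\Sigma_3)=\mathcal U$.

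**Step 6: pulling $z$.** We verify $(*)$ for $\Sigma_3*z$. In a realization of $\Sigma_4$, let $t^*$ be the time of the latest flip of $\Sigma_3$. Both triangles created by that flip belong to the last triangulation of $\Sigma_3$. The only candidates are $F_3$, which creates $jka$, and the (K) flip that creates $ks^-s$.

The flips that pull $z$ destroy the triangles
$$ks^-s,\quad kse,\quad kea,\quad jka,\quad jpk$$
in this order, since each of these flips creates a triangle destroyed by the next. For either candidate, then, $jka$ and $jpk$ are both cells at times slightly greater than $t^*$.

The edges of these two triangles satisfy condition 1 of Lemma 5. Every other diagonal is interior to one of the two fans, and satisfies condition 2 because $\Sigma_3$ is rich. Thus $(*)$ holds, and Lemma 6 completes the proof. ∎

## 5. Tangency conditions are universal

We now pass from $V$ to a space of polygons. At each step the new space maps trivially onto the previous one, by Lemma 3, and the size of the description remains $O(\Lambda)$.

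### 5.1. Bilinear inequalities

Write each $\xi_i$ as a difference of two positive variables, and carry each intermediate result of the circuits as a difference of two positive quantities. Every inequality becomes $\Phi>\Psi$. Here $\Phi$ and $\Psi$ are computed from positive variables and $1$ by separate circuits using only $+$ and $\times$. Insert an identity gate before the second input of every product gate.

Process the gates from the outputs towards the inputs. Replace the value of the current gate, wherever it is used, by a new positive variable. Require this variable to be smaller than the gate's value in a circuit for $\Phi$, and larger in a circuit for $\Psi$. By monotonicity, the new inequalities imply the old ones. Given the old ones, the new variable ranges over a nonempty open interval.

Call the variables of identity gates $w_1,w_2,\dots$ and all other variables $v_1,v_2,\dots$. Put $v_0=w_0=1$. All inequalities now have one of the forms
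$$v\lessgtr v'+v'',\qquad v\lessgtr v'w,\qquad w\lessgtr v,\qquad v>v'.$$
After multiplying terms by $v_0$ or $w_0$, each reads $B(v,w)>0$, where $B$ is a sum of at most three terms $\pm v_iw_j$.

### 5.2. Cyclic inequalities

Introduce variables $0=x_0<x_1<\cdots$ and $0=m_0<m_1<\cdots$ by setting
$$v_i=x_{i+1}-x_i,\qquad w_j=m_{j+1}-m_j.$$
Expand a form $B$ without cancelling terms. Read $+x_im_j$ as an arc from $x_i$ to $m_j$, and $-x_im_j$ as an arc in the reverse direction. Each node has equal indegree and outdegree. Add cancelling pairs of terms to connect the nodes that occur. An Euler tour then gives
$$B=\sum_{\nu}m_{(\nu)}\bigl(x_{(\nu)}-x_{(\nu+1)}\bigr), \tag{4}$$
where $\nu$ is a cyclic index.

We next give each visit of each tour its own variable. The coefficient of the visit $x_{(\nu)}$ in (4) is $m_{(\nu)}-m_{(\nu-1)}$. Its sign is known from the order of the variables. Replace this visit by a new variable, placed immediately below the old one in the order if the coefficient is nonnegative, and immediately above it otherwise.

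The new inequality implies the old one. Given the old one, the new variable ranges over a nonempty open interval. Do this for all visits $x_{(\nu)}$, and then likewise for all visits $m_{(\nu)}$.

The original variables remain in the orders, but are now *unused* in (4). Add further unused variables so that no two used $x$-variables are consecutive and the first and last are unused. Relabel the $x$-variables as $x_1<\dots<x_n$; in the rest of this section $n$ denotes their number.

### 5.3. Points and lines

Give each $x_i$ an ordinate, obtaining a point $X_i=(x_i,y_i)$. Give each $m_j$ an intercept, obtaining a line $L_j$ of slope $m_j$. We fix the unused line $L_0$ to be $y=0$. For each tour, require
$$X_{(\nu)}\text{ below }L_{(\nu)},\qquad X_{(\nu+1)}\text{ above }L_{(\nu)}. \tag{5}$$
These conditions are linear in the ordinates and intercepts. Eliminating the intercepts leaves
$$y_{(\nu)}-y_{(\nu+1)}<m_{(\nu)}(x_{(\nu)}-x_{(\nu+1)}).$$
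All visits have distinct variables, so this system is solvable exactly when every sum (4) is positive.

Now allow every horizontal translation after which all the points, and all crossings of the lines, have negative abscissa. The translation ranges over a half-line. Call the resulting space $\mathcal C$.

Thus $\mathcal C$ is the space of configurations that satisfy (5), have $x_1<\dots<x_n<0$, and have increasing slopes and intercepts, taken modulo the maps
$$(x,y)\mapsto(\alpha x,\ \beta y+\gamma x+\delta),\qquad\alpha,\beta>0. \tag{6}$$
The conditions $v_0=w_0=1$ and $L_0=\{y=0\}$ choose one representative of each class.

### 5.4. A polygon

Consider polygons whose sides, in counterclockwise order, are
$$N,\ \mu_n,\dots,\mu_1,\ N',\ \lambda_1,\dots,\lambda_n.$$
Equip them with lines $L_0,L_1,\dots$ that cross the interiors of $N$ and $N'$ and cut out pairwise disjoint chords, ordered from the $\mu$-sides to the $\lambda$-sides. We use the same name for a side and its line.

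Send $N'$ to infinity and $N$ to $x=0$, with the polygon in $x\ge0$ and the $\lambda$-sides on top. The remaining projective freedom is exactly (6). Put $X_i=\lambda_i\cap\mu_i$.

As $i$ increases, the slope of $\lambda_i$ increases and its intercept decreases. The reverse holds for $\mu_i$. It follows that $x_1<\dots<x_n<0$. For any one of our lines $L$, it also follows that the abscissas $\omega_i$ of $L\cap\lambda_i$ and $\omega'_i$ of $L\cap\mu_i$ are negative and increase with $i$.

Let $p_i=\mu_i\cap\mu_{i+1}$. For each requirement in (5), impose a tangency condition as follows.

| Requirement | Condition imposed | Equivalent form |
|---|---|---|
| $X_i$ below $L$ | $\operatorname{Tan}(L,\lambda_i,p_i)$ | $\omega'_i<\omega_i<\omega'_{i+1}$ |
| $X_i$ above $L$ | $\operatorname{Tan}(L,\lambda_i,p_{i-1})$ | $\omega'_{i-1}<\omega_i<\omega'_i$ |

Let $\mathcal D$ be the resulting space of polygons with lines, modulo projective maps.

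**Lemma 8.** Passing to the points $X_i$ and the lines $L_j$ defines a trivial map $\mathcal D\to\mathcal C$.

*Proof.* Let $\alpha_i$ and $-\beta_i$ be the slopes of $\lambda_i$ and $\mu_i$. For a line $L$ of slope $m$, put $\bar y_i=y_i-L(x_i)$. Then
$$\omega_i=x_i-\frac{\bar y_i}{\alpha_i-m},\qquad \omega'_i=x_i+\frac{\bar y_i}{\beta_i+m},$$
with positive denominators. So $\omega'_i-\omega_i$ has the sign of $\bar y_i$, and the map takes values in $\mathcal C$.

Fix a configuration in $\mathcal C$. Prescribe arbitrary abscissas $\eta_1>\dots>\eta_{n-1}>0$ for the corners $\lambda_i\cap\lambda_{i+1}$. Since $\lambda_i$ passes through $X_i$, we get
$$\alpha_{i+1}=\frac{\eta_i-x_i}{\eta_i-x_{i+1}}\,\alpha_i+\text{constant}.$$
The coefficient exceeds $1$. Hence $\alpha_i$, $\alpha_{i+1}-\alpha_i$ and the intercept of $\lambda_n$ are strictly increasing affine functions of $\alpha_1$. Parametrize the bottom sides in the same way, by the abscissas of their corners and $\beta_1$. Convexity, and the requirement that the lines cross $N$ and $N'$, are then lower bounds on $\alpha_1$ and $\beta_1$.

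For "$X_i$ below $L$", the remaining condition is $\omega_i<\omega'_{i+1}$. If $\bar y_{i+1}\ge0$ it is automatic, because $\omega_i<\omega_{i+1}\le\omega'_{i+1}$. Otherwise it reads
$$\frac{|\bar y_i|}{\alpha_i-m}+\frac{|\bar y_{i+1}|}{\beta_{i+1}+m}<x_{i+1}-x_i .$$
This holds for large $\alpha_1,\beta_1$ and is preserved when they increase. The case "above" is the same, using the index $i-1$.

So for fixed corner abscissas and any fixed difference $\alpha_1-\beta_1$, the admissible values of $\alpha_1$ form a nonempty open half-line. Lemma 3 applies. ∎

### 5.5. Replacing lines by chords

Insert one *auxiliary* vertex in each side $\mu_i$, requiring all tangency conditions to remain valid. Each new vertex must lie strictly inside finitely many half-planes, so it ranges over an open convex set. This set contains the points just beyond the middle of the side. Deleting the vertex preserves the conditions.

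Next, for each line $L$, insert two vertices $J$ and $K$ on $L$. They lie beyond the ends of its chord, towards $N$ and towards $N'$ respectively. Require the chords to remain disjoint. Each new vertex ranges over a nonempty open interval, and again deletion preserves the conditions.

The lines $L=JK$ are now determined by the polygon. We have obtained a cyclically ordered set $Q_0$ and a list of conditions $\operatorname{Tan}(JK,ea,p)$. In each of them, $ea$ is a used side $\lambda_i$, the cyclic order is
$$e,a,\dots,J,\dots,p^-,p,p^+,\dots,K,\dots,$$
and $p^\pm$ are auxiliary.

Let $\mathcal P_0$ be the space of normalized polygons on $Q_0$ satisfying these conditions. Our normalization fixes three vertices, whereas a projective class is represented by fixing four. The difference is a factor $\mathbb R^2$. We have proved:

**Proposition 9.** There is a trivial map $\mathcal P_0\to V$.

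## 6. Proof of Theorem 1

### The script

Start with the one-flip script on four non-auxiliary vertices of $Q_0$. Pull the other vertices of $Q_0$, leaving the auxiliary ones until last. By Lemma 6, the resulting script is rich and tame, and imposes no condition on the polygon.

Each pulled vertex is joined to all earlier ones, and $p^\pm$ are pulled after $p,e,a$. Hence (H) holds for every condition in our list. It continues to hold in all extensions.

For each condition $\operatorname{Tan}(JK,ea,p)$, do the following twice: pull a new vertex $\sigma$, and apply Proposition 7.

- The first time, put $j$ immediately after $J$, and $\sigma,k$ immediately after $K$.
- The second time, put $j$ immediately before $J$, and $\sigma,k$ immediately before $K$.

If $ea=\lambda_i$, the vertices $z,s$ go into the arc replacing the unused side $\lambda_{i-1}$. So no used side $ea$, and no side incident with a vertex $p$, is ever subdivided. All applications of Proposition 7 are therefore legitimate.

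The final script $\Sigma$ is tame. The space $\mathcal U(\Sigma)$ consists exactly of the polygons satisfying all the conditions $\operatorname{Tan}(jk,ea,p)$.

In the $ea$-chart, the slope of $JK$ lies between the slopes of its two copies $jk$. Thus restriction maps $\mathcal U(\Sigma)$ into $\mathcal P_0$. Also, the slope of $jK$ lies between those of $JK$ and $jk$, so $\operatorname{Tan}(jK,ea,p)$ holds as well.

Conversely, start from a point of $\mathcal P_0$ and add the pairs $j,k$ in the order of their construction. Choose $j$ subject to $\operatorname{Tan}(jK,ea,p)$, and then $k$ subject to $\operatorname{Tan}(jk,ea,p)$. Each choice ranges over an open convex set. This set is nonempty because $j$ can be taken close to $J$, and $k$ close to $K$. Add the unconstrained vertices $\sigma,s,z$ last.

By Lemma 3, $\mathcal U(\Sigma)\to\mathcal P_0$ is trivial. Hence so is the composite
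$$\mathcal M(\Sigma)\longrightarrow\mathcal U(\Sigma)\longrightarrow\mathcal P_0\longrightarrow V. \tag{7}$$

### From cones to polytopes

For a $(d-1)$-sphere $S$, let $\mathcal R_{\rm pr}(S)$ be the space of its realizations as a pointed cone in $\mathbb R^{d+1}$, modulo linear maps and positive rescaling of the generators.

A *frame* of $S$ is a set of $d+2$ vertices any $d+1$ of which are linearly independent in every such realization. Normalizing a frame gives a continuous choice of representatives for $\mathcal R_{\rm pr}(S)$. An affine realization is such a representative together with a functional positive on all generators, taken up to scale. These functionals form a nonempty open convex set. So if $S$ has a frame, Lemma 3 gives
$$\mathcal R(S)\cong\mathcal R_{\rm pr}(S)\times\mathbb R^d. \tag{8}$$

Take $S=S(\Sigma)$. In any realization, the quotient by the edge $o_0o_1$ is a polygon on all the other vertices. Hence $o_0,o_1,q_1,q_2,q_3$ form a basis, and in this basis the realization is a normalized movie.

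All five coordinates of $q_4$ are nonzero. For the three coordinates of $u_{q_4}$ this follows from convex position. For the two heights it holds because the flip $q_1q_2q_3q_4$ occurs at a unique time in $(0,1)$. These six vertices therefore form a frame. Normalizing $q_4$ by a positive diagonal matrix gives
$$\mathcal M(\Sigma)\cong\mathcal R_{\rm pr}(S)\times\mathbb R^4\cong\mathcal R(S).$$
With (7), this proves the theorem for $d=4$. The construction is purely combinatorial, takes polynomial time, and uses $O(\Lambda)$ vertices.

### Higher dimensions

Let $S$ be a shellable $(d-1)$-sphere with $n$ vertices, and let $v$ belong to a frame. The *one-point suspension* $S'$ replaces $v$ by two vertices $v',v''$. A facet $F\ni v$ is replaced by $(F\setminus\{v\})\cup\{v',v''\}$. A facet $F\not\ni v$ is replaced by $F\cup\{v'\}$ and $F\cup\{v''\}$.

Making these replacements in a shelling of $S$ gives a shelling of the $d$-sphere $S'$. The links of $v'$ and $v''$ are copies of $S$ containing all the other vertices. So replacing $v$ by $v',v''$ in the frame gives a frame of $S'$.

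In an affine realization of $S'$, put $v'$ at the origin. The other vertices have the form $w_q/h(q)$, where $w$ is a cone realization of $S$ and $h>0$. The only further condition is that $h$ induce the regular triangulation obtained by coning from $v''$ over the facets not containing it.

Such $h$ form an open convex cone. It is nonempty: take a positive linear function and lower its value at $v''$ slightly. By Lemma 3 and (8),
$$\mathcal R(S')\cong\mathcal R_{\rm pr}(S)\times\mathbb R^{n-1}\cong\mathcal R(S)\times\mathbb R^{n-1-d}.$$
Induction on $d$ completes the proof. ∎

## 7. Proof of Corollary 2

**(1)** Let $K$ be a subcomplex of the standard simplex $\Delta$. Put $f=\sum_{\tau\notin K}\prod_{i\in\tau}\xi_i$. Then $f\ge0$ on $\Delta$, and its zero set is $|K|$.

A continuous semialgebraic function on a compact semialgebraic set is linear on the simplices of a suitable triangulation [16]. So for small rational $\varepsilon>0$, the set $\{\xi\in\Delta:f(\xi)<\varepsilon\}$ deformation retracts to $|K|$; see also [6]. This set is a topological manifold with boundary, and is homotopy equivalent to its interior. After one coordinate is eliminated, the interior is defined by strict polynomial inequalities over $\mathbb Z$. Apply Theorem 1.

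**(2)** Solvability of a system of strict polynomial inequalities is $\exists\mathbb R$-complete [14]; see also [10, 17]. Theorem 1 reduces it to polytopality and supplies a shelling. Membership in $\exists\mathbb R$ follows by guessing the coordinates and the facet hyperplanes.

**(3)** Let $G$ be the facet-ridge graph of the sphere $S$ in Theorem 1. It is $d$-regular. If $S$ is polytopal, then $G$ is the graph of the polar polytope.

Conversely, suppose that $G$ is the graph of a $d$-polytope. That polytope is simple. The boundary of its polar is a simplicial sphere with facet-ridge graph $G$, and it is shellable [4]. Yang [19] proved that shellable simplicial spheres with isomorphic facet-ridge graphs are isomorphic. Hence $S$ is polytopal.

For membership in $\exists\mathbb R$, guess affinely spanning coordinates and an exposing functional for each vertex and edge. For each non-edge, guess a point of its segment that lies in the convex hull of the other vertices.

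**(4)** Apply the construction for $d=4$ to the nonempty set
$$0<2\xi_1<1,\qquad 0<\xi_{i+1}<\xi_i^2\quad(1\le i<r).$$
The resulting polytope has $O(r)$ vertices. Every realization determines a point of this set, so $0<\xi_r<2^{-2^{r-1}}$.

The number $\xi_r$ is a difference of two gaps between abscissas of points $X_i$, divided by the gap $v_0$. Up to a common factor, these abscissas are
$$\frac{\det(N,\lambda_i,\mu_i)}{\det(N',\lambda_i,\mu_i)},$$
where each line is spanned by two vertices in the quotient by $o_0o_1$. Thus $\xi_r$ is a quotient of two integer polynomials in the coordinates of boundedly many vertices. Their degrees and coefficients do not depend on $r$, and the denominator does not vanish.

If all coordinates are integers of absolute value at most $C$, it follows that $\xi_r\ge(2C)^{-c}$ for an absolute constant $c$. Hence $2C>2^{2^{r-1}/c}$. Taking $r=n+O(1)$ proves the claim. ∎

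## References

1. K. Adiprasito and A. Padrol, *The universality theorem for neighborly polytopes*, Combinatorica 37 (2017); arXiv:1402.7207.
2. J. Bokowski, G. Ewald and P. Kleinschmidt, *On combinatorial and affine automorphisms of polytopes*, Israel J. Math. 47 (1984), 123–130.
3. J. Bokowski and A. Guedes de Oliveira, *Simplicial convex 4-polytopes do not have the isotopy property*, Portugal. Math. 47 (1990), 309–318.
4. H. Bruggesser and P. Mani, *Shellable decompositions of cells and spheres*, Math. Scand. 29 (1971), 197–205.
5. J. De Loera, J. Rambau and F. Santos, *Triangulations*, Springer, 2010.
6. A. Durfee, *Neighborhoods of algebraic sets*, Trans. Amer. Math. Soc. 276 (1983), 517–530.
7. D. Eppstein, *Treetopes and their graphs*, arXiv:1510.03152.
8. T. Holleben and Y. Yang, *Polytopal Bier spheres and nonrealizable central symmetries*, arXiv:2608.07233.
9. V. Kaibel and M. Pfetsch, *Some algorithmic problems in polytope theory*, arXiv:math/0202204.
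10. N. Mnëv, *The universality theorems on the classification problem of configuration varieties and convex polytopes varieties*, Lecture Notes in Math. 1346, Springer, 1988, 527–544.
11. J. Richter-Gebert, *Realization Spaces of Polytopes*, Lecture Notes in Math. 1643, Springer, 1996.
12. J. Richter-Gebert and G. M. Ziegler, *Realization spaces of 4-polytopes are universal*, Bull. Amer. Math. Soc. 32 (1995), 403–412.
13. M. Schaefer, J. Cardinal and T. Miltzow, *The existential theory of the reals as a complexity class: a compendium*, arXiv:2407.18006.
14. M. Schaefer and D. Štefankovič, *Fixed points, Nash equilibria, and the existential theory of the reals*, Theory Comput. Syst. 60 (2017), 172–193.
15. I. Shemer, *Neighborly polytopes*, Israel J. Math. 43 (1982), 291–314.
16. M. Shiota, *Geometry of Subanalytic and Semialgebraic Sets*, Birkhäuser, 1997.
17. P. Shor, *Stretchability of pseudolines is NP-hard*, DIMACS Ser. Discrete Math. Theoret. Comput. Sci. 4 (1991), 531–554.
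18. D. Sleator, R. Tarjan and W. Thurston, *Rotation distance, triangulations, and hyperbolic geometry*, J. Amer. Math. Soc. 1 (1988), 647–681.
19. Y. Yang, *Reconstructing a shellable sphere from its facet-ridge graph*, arXiv:2401.04220.
20. G. M. Ziegler, *Recent progress on polytopes*, in Advances in Discrete and Computational Geometry, Contemp. Math. 223, Amer. Math. Soc., 1999.
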